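\documentclass[pra,aps,preprint,amsmath,amssymb]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The Cwikel--Lieb--Rozenblum inequality for $N$ particles in dimension four and higher, and Weyl's law for the number of bound states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ particles in $\R^d$, $d\ge4$, coupled by pair potentials $v_e$ whose negative parts lie in $L^{d/2}$. We prove that the number of eigenvalues at or below the bottom of the essential spectrum is at most $C\sum_F\prod_{e\in F}\int (v_e)_-^{d/2}$. Here $F$ runs over the spanning trees on the $N$ particles, and $C$ depends only on $d$, $N$ and the masses. The subsystems may have arbitrary bound states and threshold resonances. For $N=2$ this is the Cwikel--Lieb--Rozenblum inequality. Each term of the sum is attained up to a constant, and the Efimov effect makes the inequality false for $d=3$. We also obtain Weyl's law for the total number of bound states at strong coupling, and state a conjecture for fermions.
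\end{abstract}

\maketitle

\section{Introduction}

In the 1970s Rozenblum, Lieb and Cwikel \cite{roz,lieb,cwikel} proved that for $d\ge3$ the operator $-\Delta+v$ in $L^2(\R^d)$ has at most $C_d\int v_-^{d/2}$ negative eigenvalues. This bound, now called the CLR inequality, involves a single integral of the potential and has the correct order at strong coupling. It describes two particles. For $N\ge3$ particles one has to count the eigenvalues below the lowest breakup threshold $\Sigma$. The CLR inequality in configuration space does not help, because the potential energy does not decay in all directions. In three dimensions no analogue can exist. As Efimov \cite{efimov} predicted and Yafaev \cite{yafaev} proved, three particles with short--range resonant interactions have infinitely many bound states; see also \cite{sobolev}.

In the physics literature the three--body Efimov effect is confined to $2<d<4$ \cite{nishidatan,rosa}. This leaves open whether an $N$--particle CLR inequality holds for $d\ge4$. The rigorous results closest to this question concern finiteness of the discrete spectrum. Finiteness is known when $\Sigma$ comes from two--cluster decompositions only \cite{yafaev76,sigal}. Vugal'ter and Zhislin \cite{vz} proved it for three particles in symmetry classes where the two--body virtual levels are square integrable. Gridnev \cite{gridnev} proved it for $N\ge4$ and $d=3$, provided that $\Sigma=0$ and no subsystem of at most $N-2$ particles is critical. Barth, Bitter and Vugalter \cite{bbv} extended his theorem to more general potentials and all $d\ge3$, with the same kind of restriction on subsystems. Barth and Bitter \cite{bb} proved finiteness for three particles in $d\ge4$ with two--body virtual levels. All these proofs use spectral information on the subsystems, and none of them bounds the number of eigenvalues by norms of the potentials. Our aim is to prove such a bound, in a form that is optimal up to the constant.

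There are two difficulties. First, in $d=4$ a state at threshold need not be square integrable, and such resonances do produce infinitely many bound states in other geometries \cite{rauschulz}. Second, a potential in $L^{d/2}$ can consist of many wells of unrelated sizes and positions. A subsystem can then have many states at or near its threshold, and they must not be counted again at every length scale.

We use only one spectral fact, namely that all proper subsystems are bounded below by $\Sigma$. Following Rozenblum's covering idea \cite{roz}, we replace each potential by a finite set of points, away from which it is weak. The main new step is Lemma~\ref{lem:key}. It shows that a state of low energy has little mass in the transition layers between different cluster regions. This takes the place of the decay estimates for threshold states in \cite{vz,gridnev,bbv}. The rest is geometric localization \cite{simon,cfks} and a counting argument.

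Section~\ref{sec:main} states and discusses the results. Section~\ref{sec:scale} treats one length scale, and Sec.~\ref{sec:proof} sums over the scales. Weyl's law is derived in Sec.~\ref{sec:weyl}. A resolvent estimate is left to the Appendix.

We write $v_\pm=\max(\pm v,0)$, and $\chi_A$ for the indicator of $A$. The class $L^\infty_\infty$ consists of bounded functions tending to zero at infinity. A function \emph{lives in} $A$ if it vanishes almost everywhere outside $A$. Constants $C,c>0$ depend only on $d$, $N$ and the masses; any further dependence is shown by subscripts.

\section{Main Result and Discussion}\label{sec:main}

Let $d\ge4$, and let the particles have positions $r_i\in\R^d$ and masses $m_i>0$. We equip $X=\{(r_1,\dots,r_N):\sum m_ir_i=0\}$ with the norm $|x|^2=2\sum m_i|r_i|^2$. For a pair $e=\{i,j\}$ put $x^e=[2m_im_j/(m_i+m_j)]^{1/2}(r_i-r_j)$. The Hamiltonian is the form sum
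\begin{equation}
H=-\Delta+V,\qquad V=\sum_ev_e(x^e),
\end{equation}
in $L^2(X)$. We assume that $v_e\in L^{d/2}(\R^d)+L^\infty_\infty(\R^d)$ is real and that
\begin{equation}
K_e:=\int_{\R^d}(v_e)_-^{d/2}\,d\xi<\infty .
\end{equation}

The letters $a,b,c$ denote partitions of $\{1,\dots,N\}$ into clusters, and $\#a$ is the number of clusters. We write $b\le a$ if $b$ refines $a$. The finest partition is $\zero$ and the coarsest is $\one$. For a pair $e$, the relation $e\le a$ means that $e$ lies in one cluster of $a$. Let $X^a$ be the orthogonal complement in $X$ of $\{x:x^e=0\text{ for all }e\le a\}$. Put $V^a=\sum_{e\le a}v_e$ and $H^a=-\Delta+V^a$ in $L^2(X^a)$, with $H^\zero=0$ on $\mathbb C$. By the HVZ theorem \cite{simon,cfks}, $\sigma_{ess}(H)=[\Sigma,\infty)$, where
\begin{equation}
\Sigma=\min_{a\ne\one}\inf\sigma(H^a).
\end{equation}
Let $\cN(H)$ be the number of eigenvalues of $H$ in $(-\infty,\Sigma]$, counted with multiplicity.

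We regard pairs as edges of a graph on the particles. A set of pairs \emph{generates} the partition into its connected components. Let $\cF(a)$ be the set of forests that generate $a$. For $F\in\cF(a)$, the map $x\mapsto(x^e)_{e\in F}$ is a linear isomorphism of $X^a$ onto $(\R^d)^F$. Given numbers $k_e$, put
\begin{equation}
\cT_a(k_e)=\sum_{F\in\cF(a)}\prod_{e\in F}k_e,\qquad \cT_\zero=1 .
\end{equation}

\begin{theorem}\label{thm:main}
Let $d\ge4$ and $N\ge2$. There is a constant $C$, depending only on $d$, $N$ and the masses, such that
\begin{equation}\label{clr}
\cN(H)\le C\,\cT_\one(K_e)=C\sum_{F\ \mathrm{spanning\ tree}}\ \prod_{e\in F}\int_{\R^d}(v_e)_-^{d/2}\,d\xi .
\end{equation}
\end{theorem}

For three particles this reads $\cN(H)\le C(K_{12}K_{13}+K_{12}K_{23}+K_{13}K_{23})$. Since a spanning tree has $N-1$ edges, we have

\begin{corollary}
For $d\ge4$, $\cN(H)\le C(\sum_eK_e)^{N-1}$. In particular, no tuning of such potentials produces an Efimov effect.
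\end{corollary}

Every term in (\ref{clr}) is needed. Fix a spanning tree $F$. Let $v_e=-\chi_{\{|\xi|\le R_e\}}$ for $e\in F$, and $v_e=0$ otherwise. A partition $a\ne\one$ contains at most $N-2$ edges of $F$, so $\Sigma\ge-(N-2)$. On the set $\{|x^e|\le R_e,\ e\in F\}$ we have $V=-(N-1)$. If all $R_e$ are large, this set contains $c\prod R_e^d$ disjoint balls whose lowest Dirichlet eigenvalue is less than $1$. Hence $\cN(H)\ge c\prod_{e\in F}K_e$. The condition $d\ge4$ is also needed, since the Efimov effect contradicts (\ref{clr}) for $d=N=3$.

As in the two--particle case, the method gives the asymptotics at strong coupling. Let $n=\dim X=d(N-1)$, and let $L_n$ be $(2\pi)^{-n}$ times the volume of the unit ball in $\R^n$. The classical threshold is $\Sigma_\cl=\min_{a\ne\one}\operatorname{ess\,inf}V^a$.

\begin{theorem}\label{thm:weyl}
Let $d\ge4$, and suppose in addition that all $v_e$ are bounded. Then
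\begin{equation}
\lim_{\lambda\to\infty}\lambda^{-n/2}\,\cN(-\Delta+\lambda V)=L_n\int_X(\Sigma_\cl-V)_+^{n/2}\,dx<\infty .
\end{equation}
\end{theorem}

Restriction to bosonic states does not change $\Sigma$, so Theorem~\ref{thm:main} covers bosons. For fermions the threshold can be higher. Our proof uses positivity of Green's functions and does not cover that case.

\begin{conjecture}
For $d\ge4$, the bound (\ref{clr}) holds in every permutation symmetry class, with $\Sigma$ replaced by the threshold of that class.
\end{conjecture}

\section{$N$--Particle System at a Fixed Length Scale}\label{sec:scale}

In this section and the next we fix $a\ne\zero$ and consider only pairs $e\le a$. For $b\le a$ put
\begin{equation}
Q_b[u]=\int_{X^b}\bigl(|\nabla u|^2+(V^b-\Sigma)|u|^2\bigr),\qquad Q=Q_a .
\end{equation}
Here $\Sigma$ may be any real number such that
\begin{equation}\label{pos}
Q_b\ge0\qquad\text{for all }b<a .
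\end{equation}
We often use the IMS formula \cite{cfks}. For real Lipschitz functions with $\sum J_i^2=1$,
\begin{equation}
Q[u]=\sum_iQ[J_iu]-\int\sum_i|\nabla J_i|^2|u|^2 .
\end{equation}

For $b<a$ decompose $X^a=X^b\oplus Y$ orthogonally, write $y$ for the variable in $Y$, and put $I_b^\pm=\sum_{e\not\le b}(v_e)_\pm$. Then
\begin{equation}\label{split}
Q[u]=\int_YQ_b[u(\cdot,y)]\,dy+\|\nabla_yu\|^2+\int(I_b^+-I_b^-)|u|^2 .
\end{equation}
If $e\not\le b$, the map $y\mapsto y^e$ sends $Y$ onto $\R^d$. Apply the Sobolev and Hardy inequalities in the $d$ directions of $Y$ orthogonal to its kernel. For $w\ge0$ and $p\in\R^d$ this gives
\begin{equation}\label{sobhardy}
\int w(x^e)|u|^2\le C\|w\|_{d/2}\|\nabla_yu\|^2,\qquad
\int\frac{|u|^2}{|x^e-p|^2}\le C\|\nabla_yu\|^2 .
\end{equation}

Let $\mu_e$ be the measure $(v_e)_-^{d/2}d\xi$, and let $\varepsilon_0>0$. A finite nonempty set $S_e\subset\R^d$ is \emph{admissible} if every ball $B(\xi,r)$ with $\dist(\xi,S_e)>3r$ has $\mu_e$--measure at most $\varepsilon_0$. Adding points preserves admissibility.

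\begin{lemma}\label{lem:cover}
There are disjoint open balls, each of $\mu_e$--measure greater than $\varepsilon_0$, whose centers together with the origin form an admissible set $S_e$. In particular, $\#S_e\le1+K_e/\varepsilon_0$.
\end{lemma}
\begin{proof}
Call a ball heavy if its measure exceeds $\varepsilon_0$. The radii of heavy balls are bounded away from zero. Among the heavy balls disjoint from those already chosen, choose one whose radius is at most twice the infimum. This process stops after at most $K_e/\varepsilon_0$ steps. Every heavy ball of radius $r$ meets a chosen ball of radius at most $2r$.
\end{proof}

Fix admissible sets. With $n_a=N-\#a$, define on $X^a$
\begin{equation}
\delta_e(x)=\dist(x^e,S_e),\qquad s_b=\min_{e\not\le b}\delta_e,\qquad
\kappa_k=\min_F\max_{e\in F}\delta_e,\qquad \rho=\kappa_0 .
\end{equation}
Here $b<a$, $0\le k\le n_a$, and $F$ runs over forests with $n_a-k$ edges; in particular $\kappa_{n_a}=0$. All these functions are $1$--Lipschitz, and $s_b\le\rho$. The sets $\{\rho\le t\}$ are compact, and $\{\rho=0\}$ is finite. By Hardy's inequality, $u/\rho\in L^2$ for $u\in H^1(X^a)$.

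We have $\kappa_k(x)\le t$ exactly when the pairs with $\delta_e(x)\le t$ generate at most $\#a+k$ clusters. It follows that
\begin{equation}\label{kappas}
\kappa_k(x)>0\quad\Longrightarrow\quad\kappa_k(x)=s_b(x)\ \text{ for some }b<a .
\end{equation}
Indeed, take for $b$ the partition generated by the pairs with $\delta_e(x)<\kappa_k(x)$.

For a ball $B$ with center $x_0$ and radius $r$, let $kB^e\subset\R^d$ be the ball with center $x_0^e$ and radius $kr$. We shall prove the following statement by induction on $b$. It is trivial for $b=\zero$.

\begin{itemize}
\item[$(L_b)$] For all potentials and all $\Sigma$ such that $Q_c\ge0$ for every $c<b$, all $E\ge1$, and all balls $B\subset X^b$ of radius $r$, the form $Q_b$ on $H^1_0(B)$ has at most $C_E\,\cT_b(1+\mu_e(B^e))$ eigenvalues below $Er^{-2}$.
\end{itemize}

Now let $\Lambda\ge M>1$ and $\tau,\ell>0$, and let $B\subset X^a$ be a ball of radius $\Lambda\ell$. A pair $e$ is \emph{present} if $S_e$ meets $2B^e$. It is \emph{thick} if $S_e\cap2B^e$ has diameter greater than $\tau\ell$. A partition $b<a$ is \emph{singular} if some $e\not\le b$ is thick, and \emph{regular} otherwise. Put
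\begin{equation}
O=\{x\in B:\ \ell<\rho(x)<M\ell\},\qquad
m(B)=\sum_{b\ \mathrm{singular}}\cT_b\bigl(1+\mu_e(B^e)\bigr).
\end{equation}

\begin{theorem}\label{thm:local}
Assume (\ref{pos}), and $(L_b)$ for all $b<a$. There is $c_0>0$, depending only on $d$, $N$ and the masses, with the following property. For all $\Lambda\ge M>1$ one can choose $\tau,\varepsilon_0\in(0,\frac12]$, independently of the potentials, $\Sigma$, $S_e$, $\ell$ and $B$, so that
\begin{equation}
Q[u]\ge4c_0\int\frac{|u|^2}{\rho^2}
\end{equation}
on a subspace of $H^1_0(O)$ of codimension at most $C_{M,\Lambda}\,m(B)$.
\end{theorem}

By scaling we may take $\ell=1$, and we may assume $O\ne\emptyset$. We begin with some preparations. The numbers $\tau,\varepsilon\in(0,\frac12]$ will be fixed later, and $\varepsilon_0$ is chosen after them.

The set $B^e\cap\{\dist(\cdot,S_e)\ge\tau\}$ is covered by $C(\Lambda/\tau)^d$ balls of radius $\tau/4$ centered in it. Its $\mu_e$--measure is therefore at most $C(\Lambda/\tau)^d\varepsilon_0$. We take $\varepsilon_0$ so small that this is at most $1$ and, by (\ref{sobhardy}),
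\begin{equation}\label{small}
\int_{B\cap\{s_b\ge\tau\}}I_b^-|u|^2\le\varepsilon\|\nabla_yu\|^2\qquad(b<a).
\end{equation}
If $u\in H^1_0(O)$ lives in $\{s_b\ge\tau\}$, then (\ref{split}) and (\ref{pos}) give
\begin{equation}\label{channel}
Q[u]\ge\int_YQ_b[u(\cdot,y)]\,dy+\tfrac12\|\nabla_yu\|^2\ge\tfrac12\|\nabla_yu\|^2 .
\end{equation}

Suppose that $b$ is regular. Choose $p_e\in S_e\cap2B^e$ for each present pair $e\not\le b$, and let $D(x)=\min|x^e-p_e|$ over these pairs. On $O$ we have $s_b\le\rho<\Lambda$, so the distance $s_b$ is attained at a point of some $S_e\cap2B^e$. Together with (\ref{sobhardy}) this yields
\begin{equation}\label{regular}
s_b\le D\le s_b+\tau\quad\text{on }O,\qquad\int\frac{|u|^2}{D^2}\le C\|\nabla_yu\|^2 .
\end{equation}

Suppose that $b$ is singular. The ball $B$ lies in a product of two balls of radius $\Lambda$, one in $X^b$ and one in $Y$. On this product, the middle expression in (\ref{channel}) is the form of a sum of two nonnegative Dirichlet operators in separate variables. By $(L_b)$, it is therefore at least
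\begin{equation}\label{singular}
E\|u\|^2\quad\text{on a subspace of codimension at most }C_{E,\Lambda}\,m(B),
\end{equation}
for any given $E\ge1$.

Finally, let $j_b=\min\{(s_b-\frac12)_+,\frac12\}$. By (\ref{kappas}), at each point of $O$ some $j_b$ equals $\frac12$. The functions $j_b/(\sum_cj_c^2)^{1/2}$ thus form a partition of unity on $O$ with bounded gradients. By the IMS formula and (\ref{channel}), there is $C_1\ge1$, depending only on $N$, such that
\begin{equation}\label{q}
q[u]:=Q[u]+C_1\|u\|^2\ge\|u\|^2\qquad(u\in H^1_0(O)).
\end{equation}
In particular, for a Lipschitz function $\vartheta$,
\begin{equation}\label{cut}
q[u\cos\vartheta]\le q[u]+\int|\nabla\vartheta|^2|u|^2 .
\end{equation}

\begin{lemma}\label{lem:key}
Let $R\in(0,1]$, and let $\tau,\varepsilon$ be sufficiently small depending on $R$. Then for every $b<a$,
\begin{equation}\label{key}
\|\chi_{\{R\le s_b\le2R\}}u\|^2\le CR^2q[u]
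\end{equation}
on a subspace of $H^1_0(O)$ of codimension at most $C_{R,\Lambda}\,m(B)$. The constant $C$ in (\ref{key}) does not depend on $R$, $M$ or $\Lambda$.
\end{lemma}

We first show how the lemma is used.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $h$ be a large integer, and put $t_k=2^{-k(h+1)}$. For $1\le k\le n_a$ let $\phi_k$ equal $0$ where $\kappa_k\le t_k$, equal $\pi/2$ where $\kappa_k\ge2^ht_k=t_{k-1}/2$, and be linear in $\ln\kappa_k$ in between. Note that $\phi_{n_a}=0$. The functions $J_k=\cos\phi_k\prod_{1\le i<k}\sin\phi_i$ satisfy
\begin{equation}
\sum_kJ_k^2=1,\qquad\sum_k|\nabla J_k|^2\le\sum_k|\nabla\phi_k|^2 .
\end{equation}

We have $|\nabla\phi_k|\le C/(h\kappa_k)$, and this gradient lives in the $h$ layers $\{R\le\kappa_k\le2R\}$ with $R=2^it_k$, $0\le i<h$. By (\ref{kappas}), each layer is covered by the sets $\{R\le s_b\le2R\}$. Choose $\tau\le t_{n_a}$ and $\varepsilon$ so that Lemma~\ref{lem:key} applies to these finitely many values of $R$. On a subspace of codimension at most $C_{h,\Lambda}m(B)$, each layer then contributes at most $Ch^{-2}q[u]$ to the localization error. Hence
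\begin{equation}\label{ims}
Q[u]+Ch^{-1}q[u]\ge\sum_kQ[J_ku].
\end{equation}

The function $J_ku$ lives in $W_k=\{\kappa_k\le t_{k-1}/2,\ \kappa_{k-1}\ge t_{k-1}\}$. For $x\in W_k$, let $b(x)$ be generated by the pairs with $\delta_e(x)\le t_{k-1}/2$. It has at most $\#a+k$ clusters. The pairs with $\delta_e(x)<t_{k-1}$ generate a coarser partition with at least $\#a+k$ clusters, so the two partitions coincide. Consequently $\#b(x)=\#a+k$ and $s_{b(x)}(x)\ge t_{k-1}$. Moreover, $b(x)=b(x')$ whenever $x,x'\in W_k$ and $|x-x'|<t_{k-1}/2$.

Thus $J_ku$ splits into pieces $u_b\in H^1_0(O)$, indexed by the partitions $b<a$ with $\#b=\#a+k$, which live at positive distance from each other. Each $u_b$ depends linearly on $u$ and lives in $\{s_b\ge\tau\}$. Also
\begin{equation}
\sum_kQ[J_ku]=\sum_{b<a}Q[u_b],\qquad\sum_{b<a}|u_b|^2=|u|^2 .
\end{equation}

If $b$ is regular, then $D\le2\rho$ on $O$, and (\ref{channel}), (\ref{regular}) give $Q[u_b]\ge c_1\int|u_b|^2\rho^{-2}$. The constant $c_1\in(0,1]$ depends only on $d$, $N$ and the masses. If $b$ is singular, the same inequality follows from (\ref{singular}) with $E=1$, at the cost of $C_\Lambda m(B)$ further linear conditions on $u$. Since $\|u\|^2\le M^2\int|u|^2\rho^{-2}$, inequality (\ref{ims}) becomes
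\begin{equation}
(1+Ch^{-1})\,Q[u]\ge(c_1-CC_1M^2h^{-1})\int\frac{|u|^2}{\rho^2}.
\end{equation}
Taking $h$ large, depending on $M$, proves the theorem with $c_0=c_1/16$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We require $\tau\le R/2$. First let $b$ be singular. Choose $\vartheta$ equal to $\pi/2$ on $\{s_b\le R/2\}$ and to $0$ on $\{s_b\ge R\}$, with $|\nabla\vartheta|\le C/R$. Apply (\ref{channel}) and (\ref{singular}) to $u\cos\vartheta$, with $E=R^{-4}$. By (\ref{q}) and (\ref{cut}), on a subspace of the stated codimension,
\begin{equation}
R^{-4}\|u\cos\vartheta\|^2\le q[u\cos\vartheta]\le CR^{-2}q[u].
\end{equation}
This implies (\ref{key}).

Now let $b$ be regular. We prove (\ref{key}) for all $u\in H^1_0(O)$. Since $q[|u|]\le q[u]$, we may assume $u\ge0$. Put $f=\chi_{\{R\le s_b\le2R\}}u$. By (\ref{regular}), $f$ lives in $\{R\le D\le3R\}$. On $H^1_0(O)$ consider the closed positive form
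\begin{equation}
\alpha[w]=q[w]+\int I_b^-|w|^2\ge\|\nabla_yw\|^2 .
\end{equation}
Let $\varphi\in H^1_0(O)$ solve $\alpha(\varphi,w)=(f,w)$ for all $w\in H^1_0(O)$. By (\ref{regular}), $\alpha[\varphi]=(f,\varphi)\le CR\|f\|\,\alpha[\varphi]^{1/2}$. Hence
\begin{equation}\label{energy}
\alpha[\varphi]^{1/2}\le CR\|f\| .
\end{equation}

We next remove the repulsive intercluster potentials by domination, as is done in \cite[Lemma~1]{gridnev}. Let $H_b\ge0$ be the operator in $L^2(X^a)$ with form $\int Q_b\,dy+\|\nabla_y\cdot\|^2$, and put $\varphi_0=(H_b+1)^{-1}f$. Testing the equations for $\varphi$ and $\varphi_0$ with their negative parts shows that both are nonnegative. Then $w=(\varphi-\varphi_0)_+$ belongs to $H^1_0(O)$. Testing both equations with $w$ gives
\begin{equation}
\|(H_b+1)^{1/2}w\|^2=-\int(I_b^++C_1-1)\varphi w\le0 .
\end{equation}
So $0\le\varphi\le\varphi_0$. By Lemma~\ref{lem:res} of the Appendix, and because $d\ge4$,
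\begin{equation}\label{near}
\|\chi_{\{D\le4r\}}\varphi\|\le C_R\,r^{d/2}\|f\|\le C_R\,r^2\|f\|\qquad(0<r\le R/8).
\end{equation}

Let $k$ be an integer with $2^{-k}\le R/8$, and require $\tau,\varepsilon\le2^{-2k}$. Among the $k$ values $r=2^{-i}$, $k\le i<2k$, there is one for which
\begin{equation}
\|\chi_{\{r<D<2r\}}u\|^2\le k^{-1}\|u\|^2 .
\end{equation}
Fix this $r$. Let $\zeta=\cos\vartheta$, where $\vartheta$ is a function of $D$ that increases linearly from $0$ at $D\le r$ to $\pi/2$ at $D\ge2r$. Let $\psi$ be a function of $D$ that decreases linearly from $1$ at $D\le2r$ to $0$ at $D\ge4r$. By (\ref{cut}) and (\ref{q}),
\begin{equation}\label{zeta}
q[\zeta u]^{1/2}\le\bigl(1+Cr^{-1}k^{-1/2}\bigr)q[u]^{1/2}.
\end{equation}
Since $\psi f=0$, the equation for $\varphi$ and (\ref{near}) give
\begin{equation}\label{psi}
q[\psi\varphi]\le\alpha[\psi\varphi]=\alpha(\varphi,\psi^2\varphi)+\int|\nabla\psi|^2\varphi^2\le C_R\,r^2\|f\|^2 .
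\end{equation}

We have $\zeta f=0$, and $\psi=1$ wherever $\zeta\ne0$. Therefore
\begin{equation}\label{identity}
\|f\|^2=\alpha\bigl(\varphi,(1-\zeta)u\bigr)=q(\varphi,u)-q(\psi\varphi,\zeta u)+\int I_b^-\varphi\,(1-\zeta)u .
\end{equation}
The form $q$ is positive, so the Cauchy--Schwarz inequality applies to it. By (\ref{energy}), (\ref{zeta}) and (\ref{psi}),
\begin{equation}
|q(\varphi,u)|\le CR\|f\|\,q[u]^{1/2},\qquad
|q(\psi\varphi,\zeta u)|\le C_R\bigl(2^{-k}+k^{-1/2}\bigr)\|f\|\,q[u]^{1/2}.
\end{equation}
The function $(1-\zeta)u$ lives in $\{s_b\ge r-\tau\}\subset\{s_b\ge\tau\}$. By (\ref{channel}) and (\ref{zeta}), the norm of its $y$--gradient is at most $Cr^{-1}q[u]^{1/2}$. By (\ref{small}) and (\ref{energy}), the last term in (\ref{identity}) is then at most
\begin{equation}
\varepsilon\|\nabla_y\varphi\|\,\|\nabla_y((1-\zeta)u)\|\le C\varepsilon r^{-1}R\|f\|\,q[u]^{1/2}\le CR\|f\|\,q[u]^{1/2}.
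\end{equation}
Choose $k$, depending on $R$, so that $C_R(2^{-k}+k^{-1/2})\le R$. Then (\ref{identity}) gives $\|f\|\le CRq[u]^{1/2}$.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

We keep the hypotheses of Theorem~\ref{thm:local}. Choose $L$ with $\pi^2/(4L^2)\le c_0$, and put $M=e^{2L}$ and $\ell_j=e^{jL}$ for $j\in\mathbb Z$. Let
\begin{equation}
\eta_j=\cos\Bigl(\frac\pi2\bigl(L^{-1}\ln\rho-j-1\bigr)\Bigr)\quad\text{on }\{\ell_j<\rho<M\ell_j\},
\end{equation}
and $\eta_j=0$ elsewhere. Almost everywhere, $\sum\eta_j^2=1$ and $\sum|\nabla\eta_j|^2\le c_0\rho^{-2}$.

For each $j$ cover $X^a$ by balls $B_{jz}$ of radius $\Lambda\ell_j$, centered at the points $z$ of a cubic lattice of spacing $\Lambda\ell_j/\dim X^a$. Take Lipschitz functions $\omega_{jz}$ living in $B_{jz}$, with $\sum_z\omega_{jz}^2=1$ and $\sum_z|\nabla\omega_{jz}|^2\le C(\Lambda\ell_j)^{-2}$. Fix $\Lambda\ge M$ so large that the last bound is at most $c_0(M\ell_j)^{-2}$. Then fix $\tau$ and $\varepsilon_0$ by Theorem~\ref{thm:local}. All these parameters depend only on $d$, $N$ and the masses.

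With $u_{jz}=\omega_{jz}\eta_ju$, the IMS formula gives
\begin{equation}\label{global}
Q[u]-c_0\int\frac{|u|^2}{\rho^2}\ge\sum_{j,z}\Bigl(Q[u_{jz}]-3c_0\int\frac{|u_{jz}|^2}{\rho^2}\Bigr).
\end{equation}
Here and below we keep only those balls $B_{jz}$ that meet $\{\ell_j<\rho<M\ell_j\}$.

\begin{lemma}\label{lem:count}
$\sum_{j,z}m(B_{jz})\le C\,\cT_a(K_e+\#S_e)$.
\end{lemma}

The lemma is proved after the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:local}, (\ref{global}) and Lemma~\ref{lem:count}, for any admissible sets $S_e$,
\begin{equation}\label{G}
Q_a[u]\ge c_0\int\frac{|u|^2}{\rho^2}\quad\text{on a subspace of codimension at most }C\,\cT_a(K_e+\#S_e)
\end{equation}
in $H^1(X^a)$.

Let us deduce $(L_a)$. Given a ball $B$ of radius $r$ and $E\ge1$, replace each $(v_e)_-$ by its restriction to $B^e$. This preserves (\ref{pos}) and does not change $Q_a$ on $H^1_0(B)$. Take the sets of Lemma~\ref{lem:cover} for the new potentials. Add $C_E$ points to each of them so that all $\delta_e\le r(c_0/E)^{1/2}$ on $B$. Then $c_0\rho^{-2}\ge Er^{-2}$ on $B$, and (\ref{G}) implies $(L_a)$. By induction, $(L_a)$ and (\ref{G}) hold for all $a\ne\zero$.

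Now take $a=\one$ and let $\Sigma$ be the HVZ threshold, so that (\ref{pos}) holds. On the spectral subspace of $H$ for $(-\infty,\Sigma]$ we have $Q\le0$. It therefore meets the subspace in (\ref{G}) only at zero. With the sets of Lemma~\ref{lem:cover} we obtain
\begin{equation}\label{almost}
\cN(H)\le C\,\cT_\one(1+K_e).
\end{equation}

It remains to remove the term $1$. Call $e$ strong if $K_e>c_2$, where $c_2>0$ is a small constant. Suppose that the strong pairs generate a partition $b\ne\one$. For $c_2$ small enough, (\ref{split}) and (\ref{sobhardy}) give $Q[u]\ge\frac12\|\nabla_yu\|^2>0$ for all $u\ne0$, so $\cN(H)=0$. Otherwise the strong edges of any spanning tree $F$ extend to a spanning tree $F'$ of strong edges. Then $\prod_F(1+K_e)\le C\prod_{F'}K_e$, and (\ref{clr}) follows from (\ref{almost}).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
We use the farthest--point ordering \cite{gonzalez} of $S_e$. Choose $\xi_1\in S_e$ arbitrarily, and let $\xi_i$ be a point of $S_e$ farthest from $\{\xi_1,\dots,\xi_{i-1}\}$. Denote this distance by $\varrho_i$, with $\varrho_1=\infty$. The sequence $\varrho_i$ is nonincreasing. For every $t>0$, each point of $S_e$ lies within $t$ of some $\xi_i$ with $\varrho_i>t$.

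Let $\nu_{e,j}$ be the counting measure of the points $\xi_i$ with $\tau\ell_j/3<\varrho_i\le5\Lambda\ell_j$. Each point is counted for boundedly many $j$, so
\begin{equation}\label{nu}
\sum_j\nu_{e,j}(A)\le C\,\#(S_e\cap A)\qquad(A\subset\R^d).
\end{equation}

Suppose that $e$ is thick for $B=B_{jz}$. Then $S_e\cap2B^e$ contains two points more than $\tau\ell_j$ apart. Approximate them within $\tau\ell_j/3$ by points $\xi_i,\xi_k$ with $\varrho_i,\varrho_k>\tau\ell_j/3$. These points are distinct, say $i>k$. Then $\varrho_i\le|\xi_i-\xi_k|\le5\Lambda\ell_j$ and $\xi_i\in3B^e$. Hence $\nu_{e,j}(3B^e)\ge1$.

Let $\pi_f$ be the sum of $\mu_f$ and the counting measure of $S_f$. If the pair $f$ is present, then $\pi_f(3B^f)\ge1+\mu_f(B^f)$. If it is not present, then $\mu_f(B^f)\le1$ by the choice of $\varepsilon_0$. The present pairs generate $a$, because $\rho<\Lambda\ell_j$ somewhere in $B$.

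Let $b$ be singular, let $e\not\le b$ be thick, and let $F_0\in\cF(b)$. The present edges of $F_0$ together with $e$ form a forest. It extends by present edges to some $F\in\cF(a)$. This proves
\begin{equation}\label{mbound}
m(B)\le C\sum_{F\in\cF(a)}\sum_{e\in F}\nu_{e,j}(3B^e)\prod_{f\in F\setminus\{e\}}\pi_f(3B^f).
\end{equation}

Fix $j$ and $F$. Since $x\mapsto(x^f)_{f\in F}$ is an isomorphism, the sets $\prod_{f\in F}3B_{jz}^f$ have bounded overlap as $z$ varies. The sum over $z$ of one term in (\ref{mbound}) is therefore at most $C\nu_{e,j}(\R^d)\prod_{f\ne e}(K_f+\#S_f)$. Summing over $j$ by (\ref{nu}) completes the proof.
\end{proof}

The only step that fails for $d=3$ is the second inequality in (\ref{near}). In that dimension the term $q(\psi\varphi,\zeta u)$ acquires an extra factor $r^{-1/2}$, which the gain $k^{-1/2}$ cannot compensate. This agrees with the behavior of a three--dimensional resonance $|\xi|^{-1}$. Its mass in the layer $R\le|\xi|\le2R$ is of order $R$, rather than $R^2$ as in (\ref{key}).

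\section{The Strong Coupling Limit}\label{sec:weyl}

We use the ordinary Weyl law \cite{flw} in the following form. If $\Omega\subset\R^n$ is a ball and $W$ is bounded and real, the number of negative Dirichlet eigenvalues of $-\Delta+\lambda W$ in $\Omega$ is $\lambda^{n/2}L_n\int_\Omega W_-^{n/2}+o(\lambda^{n/2})$.

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
Let $H_\lambda=-\Delta+\lambda V$, and let $\Sigma_\lambda$ be its threshold. Clearly $\Sigma_\lambda\ge\lambda\Sigma_\cl$. Fixed trial functions living mostly where $V^a$ is close to its essential infimum show that $\Sigma_\lambda/\lambda\to\Sigma_\cl$. Restricting to large balls with Dirichlet conditions, we get
\begin{equation}
\liminf_{\lambda\to\infty}\lambda^{-n/2}\cN(H_\lambda)\ge L_n\int_X(\Sigma_\cl-V)_+^{n/2}.
\end{equation}
The integral is finite by Theorem~\ref{thm:main}.

For the upper bound take $a=\one$, and take the sets $S_e$ of Lemma~\ref{lem:cover} for the potentials $\lambda v_e$. They contain the origin, so $\rho(x)\le|x|$. Given $R>0$, choose radial functions with $J_0^2+J_1^2=1$ and $|\nabla J_0|^2+|\nabla J_1|^2\le c_0/(2|x|^2)$, such that $J_1$ lives in $\{|x|\ge R\}$ and $J_0$ lives in a ball $\Omega$ of radius $CR$. The IMS formula, Theorem~\ref{thm:local} and (\ref{global}) for $J_1u$ give
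\begin{equation}\label{inout}
\cN(H_\lambda)\le\cN_{\rm in}+C\sum\nolimits'm(B_{jz}).
\end{equation}
Here $\cN_{\rm in}$ is the number of Dirichlet eigenvalues of $H_\lambda$ in $\Omega$ below $\Sigma_\lambda+c_0R^{-2}$. The prime restricts the sum to balls meeting $\{|x|\ge R\}$. By the ordinary Weyl law,
\begin{equation}
\limsup_{\lambda\to\infty}\lambda^{-n/2}\cN_{\rm in}\le L_n\int_X(\Sigma_\cl-V)_+^{n/2}.
\end{equation}

Choose $t=cR$ so that $\max_{f\in F}|x^f|\ge5t$ for all spanning trees $F$ and all $|x|\ge R$. Put $A=\{\xi\in\R^d:|\xi|\ge t\}$. If a ball $B$ in the primed sum has radius at most $t$, then every spanning tree contains an edge $f$ with $3B^f\subset A$. In each term of (\ref{mbound}), one of the measures may then be restricted to $A$. For balls of radius greater than $t$, the points counted by the measures $\nu_{e,j}$ are more than $\tau t/(3\Lambda)$ apart. At most $C$ of these points lie outside $A$. Summing as in Lemma~\ref{lem:count}, we obtain
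\begin{equation}
\sum\nolimits'm(B_{jz})\le C\bigl(1+\lambda^{d/2}\max_eK_e\bigr)^{N-2}\sum_e\Bigl(1+\#(S_e\cap A)+\lambda^{d/2}\int_A(v_e)_-^{d/2}\Bigr).
\end{equation}

Consider the disjoint balls of Lemma~\ref{lem:cover} with centers in $A$. Those that meet $\{|\xi|<t/2\}$ contain disjoint balls of radius $t/4$ inside $\{|\xi|\le t\}$, so there are at most $C$ of them. The others lie in $\{|\xi|\ge t/2\}$. Hence
\begin{equation}
\#(S_e\cap A)\le C+C\lambda^{d/2}\int_{|\xi|\ge t/2}(v_e)_-^{d/2}.
\end{equation}
Divide (\ref{inout}) by $\lambda^{n/2}$, and let first $\lambda\to\infty$ and then $R\to\infty$. The primed sum disappears in the limit, and the theorem follows.
\end{proof}

\appendix
\section{A Resolvent Estimate}

Let $b<a$ and $Q_b\ge0$. Let $h_b$ be the operator of $Q_b$, so that $H_b=h_b-\Delta_y$. Let $D(x)=\min|x^e-p_e|$, where the minimum is over a nonempty set of pairs $e\not\le b$. The proof below uses the exponential weight method of Davies \cite{davies}.

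\begin{lemma}\label{lem:res}
If $f\in L^2(X^a)$ lives in $\{D\ge R\}$ and $0<r\le R/8$, then
\begin{equation}
\|\chi_{\{D\le4r\}}(H_b+1)^{-1}f\|\le C_R\,r^{d/2}\|f\| .
\end{equation}
\end{lemma}
\begin{proof}
The function $g=\min\{(D-4r)_+,R/2\}$ is bounded and $1$--Lipschitz. For $t>0$ put $G=\exp(g/\sqrt t)$ and $U_s=\exp[-s(h_b-\frac12\Delta_y)]$. Then
\begin{equation}\label{factor}
\chi_{\{D\le4r\}}e^{-tH_b}f=\bigl[\chi_{\{D\le4r\}}e^{t\Delta_y/2}G\bigr]\bigl[G^{-1}U_tG\bigr]G^{-1}f .
\end{equation}
Since $g=R/2$ wherever $f\ne0$, we have $\|G^{-1}f\|=e^{-R/(2\sqrt t)}\|f\|$.

The generator of $U_s$ is nonnegative, and $|\nabla\ln G|^2\le1/t$. Differentiation therefore gives
\begin{equation}
\frac{d}{ds}\|G^{-1}U_sw\|^2\le\frac2t\|G^{-1}U_sw\|^2 .
\end{equation}
Thus the second factor in (\ref{factor}) has norm at most $\exp(1)$.

The first factor acts only in $y$. If $D(x)\le4r$ and $x'$ differs from $x$ only in the $Y$--component, then $g(x')\le|y-y'|$. Using $-s^2/2+s\le-s^2/4+1$ with $s=|y-y'|/\sqrt t$, we see that its kernel is bounded by that of $C\chi_{\{D\le4r\}}e^{t\Delta_y}$. Fix the variable in $X^b$ and a pair $e$. The condition $|x^e-p_e|\le4r$ confines $d$ coordinates of $y$ to a set of volume $Cr^d$. Estimating the Hilbert--Schmidt norm in these coordinates gives $\|\chi_{\{D\le4r\}}e^{t\Delta_y}\|\le Cr^{d/2}t^{-d/4}$.

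Multiply (\ref{factor}) by $e^{-t}$ and integrate over $t$. The lemma follows with
\begin{equation}
C_R=C\int_0^\infty t^{-d/4}e^{-t-R/(2\sqrt t)}\,dt<\infty .\qedhere
\end{equation}
\end{proof}

\end{document}
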